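\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{claim}{Claim}[section]
\numberwithin{equation}{section}

\def\Ric{\mathrm{Ric}}
\def\Rm{\mathrm{Rm}}
\def\R{\mathbb{R}}
\def\L{\mathcal{L}}
\def\e{\varepsilon}
\def\bn{\bar\nabla}

\begin{document}

\title[Expanding solitons from Einstein metrics]{Expanding Ricci solitons from Poincar\'e--Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct complete expanding gradient Ricci solitons coming out of cones of negative scalar curvature, without any symmetry or K\"ahler structure. Let $h$ be any metric in the conformal infinity of a non-degenerate Poincar\'e--Einstein manifold $M^n$, $n\geq 4$. For all large $\lambda$, the cone over $\lambda^2h$ is the asymptotic cone of an expander on $M$, whose Morse index equals that of the Einstein metric. This applies to all convex co-compact hyperbolic manifolds, and to every metric on the sphere whose conformal class is close to the round one. The proof solves the soliton equation in DeTurck gauge against a background with a long hyperbolic neck.
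\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$ be a complete Riemannian manifold and write $m=n-1$. We call $(M,g,f)$ an expanding gradient Ricci soliton, or an expander, if
\begin{equation}\label{eqn:soliton}
\Ric(g)+mg=\nabla^2f.
\end{equation}
The constant $m$ can be replaced by any positive number by scaling. Given a closed Riemannian manifold $(\Sigma,\gamma)$, possibly disconnected, the expander is said to be asymptotic to the cone $C(\Sigma,\gamma)$ if the complement of a compact set can be identified with $(r_0,\infty)\times\Sigma$ so that
\begin{equation}\label{eqn:AC}
|\nabla^k(g-g_C)|=O(r^{-2-k})\quad\text{for all } k\geq 0,\qquad g_C=dr^2+r^2\gamma .
\end{equation}
The norm and connection here are those of $g_C$. Such a soliton generates a self-similar Ricci flow which starts from the cone and has curvature $O(t^{-1})$. These flows are the basic models for resolving conical singularities \cite{FIK,GS}.

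The problem we study is to decide which cones arise in this way. Lott--Wilson \cite{LW} showed that there is no obstruction at the level of formal expansions at infinity. The global existence theory has developed along three lines. The first assumes non-negative curvature. Schulze--Simon \cite{SS} and Deruelle \cite{Der} treated cones with non-negative curvature operator, see also \cite{CLL}, and Bamler--Chen \cite{BC} used a degree theory to fill every cone over $S^3$ of non-negative scalar curvature. The second is the K\"ahler theory of Conlon--Deruelle \cite{CD} and Conlon--Deruelle--Sun \cite{CDS}. The third imposes enough symmetry to reduce \eqref{eqn:soliton} to an ODE, see for example \cite{GK,AK,NW,Raj}. Non-degenerate examples can moreover be perturbed, as in \cite{BCC}.

Bamler--Chen \cite{BC} asked whether their condition on the scalar curvature can be dropped. As far as we know, the only cones of negative scalar curvature that have been filled are symmetric or K\"ahler ones and their small perturbations. We address this regime through the large cones $C(\Sigma,\lambda^2h)$, $\lambda\gg1$, whose scalar curvature is negative whatever $h$ is. We show that their fillings can be obtained from a problem which sees only the conformal class of $h$.

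Let $\overline M$ be a compact connected manifold with interior $M$, non-empty boundary $\Sigma$ and boundary defining function $x$. A metric $g_+$ on $M$ is Poincar\'e--Einstein if $\Ric(g_+)=-mg_+$ and $x^2g_+$ extends to a $C^2$ metric on $\overline M$ which induces a smooth conformal class on $\Sigma$. This class is called the conformal infinity. Note that $g_+$ solves \eqref{eqn:soliton} with $f=0$.

To any solution of \eqref{eqn:soliton} we attach the operator and quadratic form
\[
L_fv=\Delta v+\nabla_{\nabla f}v+2\Rm(v),\qquad q(v)=\int_M\left(|\nabla v|^2-2\langle \Rm(v),v\rangle\right)e^f\,d\mu
\]
on symmetric $2$-tensors. Here $\Rm(v)_{ij}=R_{ikjl}v^{kl}$, with the sign for which $\Rm(g)=\Ric$. The solution is \emph{non-degenerate} if $L_f$ has no kernel in $L^2(e^fd\mu)$. Its \emph{index} is the maximal dimension of a space of compactly supported tensors on which $q$ is negative definite. It is \emph{strictly stable} if it is non-degenerate with index zero.

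\begin{thm}\label{thm:main}
Suppose $(M^n,g_+)$, $n\geq4$, is a non-degenerate Poincar\'e--Einstein manifold and $h$ is any smooth metric in its conformal infinity. Then there is $\lambda_0>0$ such that for every $\lambda\geq\lambda_0$, there is an expander $(M,g_\lambda,f_\lambda)$ with the following properties:
\begin{enumerate}
\item it is asymptotic to $C(\Sigma,\lambda^2h)$;
\item $g_\lambda\to g_+$ and $df_\lambda\to0$ in $C^\infty_{loc}(M)$ as $\lambda\to\infty$;
\item it is non-degenerate and has the same index as $g_+$.
\end{enumerate}
\end{thm}

There is no restriction on the conformal factor of $h$, so the links need not be close to symmetric or Sasakian ones. By (3), a non-degenerate Poincar\'e--Einstein metric of positive index produces unstable expanders, which are the input for the non self-similar flows of Deruelle--Ozuch--Schulze \cite{DOS}. The theorem does not decide the existence problem for every cone: it needs an Einstein filling of the conformal class, and $\lambda_0$ depends on $h$ and $g_+$.

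The main difficulty is that the geometry degenerates as $\lambda\to\infty$. The Einstein core is joined to the conical end by an almost hyperbolic neck of length about $\log\lambda$, and the soliton field is unbounded on the end. The transition is modelled on a soliton with one cuspidal and one conical end, found by Ramos \cite{Ram} in dimension three. Our key observation is that the power $-3/2$ of its warping function is a barrier for the linearized operator on the neck, the transition region and the cone simultaneously. On the neck, this is a barrier of the type used by Graham--Lee \cite{GL}, and it is the reason for assuming $n\geq4$. The gauge of DeTurck \cite{DeT} then gives a soliton which is not a-priori gradient. This issue was resolved by positivity of curvature in \cite{Der} and by a continuity argument in \cite{BC}. Here we resolve it by a maximum principle for $1$-forms.

Combining Theorem~\ref{thm:main} with the Einstein metrics of Graham--Lee \cite{GL} and J.~M.~Lee \cite{Lee} gives the following.

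\begin{cor}\label{cor:hyp}
Suppose $M^n$, $n\geq4$, is a non-compact convex co-compact hyperbolic manifold with conformal infinity $(\Sigma,[h_0])$. There is a neighbourhood $\mathcal U$ of $h_0$ in the smooth topology such that if $h$ is conformal to a metric in $\mathcal U$, then for all large $\lambda$, the manifold $M$ carries a strictly stable expander asymptotic to $C(\Sigma,\lambda^2h)$.
\end{cor}

For $M=\mathbb H^4$, this answers the question of Bamler--Chen affirmatively for all large multiples of any metric in an open set of conformal classes on $S^3$. The non-uniqueness of Einstein fillings of flat tori, observed by Anderson \cite{And}, also carries over.

\begin{cor}\label{cor:many}
Let $h$ be a metric on $T^3$ which is conformal to a flat metric, and let $N\in\mathbb N$. For all large $\lambda$, there are $N$ pairwise non-isometric, strictly stable expanders on $\R^2\times T^2$ asymptotic to $C(T^3,\lambda^2h)$.
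\end{cor}

Section~\ref{sec:pre} contains the model soliton, the approximate solution and the linear estimates. In Section~\ref{sec:exist}, we correct the approximate solution to an asymptotically conical expander. In Section~\ref{sec:index}, we compute its index and prove the results stated above.

\section{Some preliminaries on approximate solitons}\label{sec:pre}

\subsection{A soliton with a cusp and a conical end}

We need the following version of the soliton in \cite{Ram}, in arbitrary dimension.

\begin{lma}\label{lma:model}
There are smooth functions $a>0$ and $f_0$ on $\R$ such that $ds^2+a(s)^2g_{\R^m}$ and $f_0(s)$ solve \eqref{eqn:soliton}. With $y=a'/a$, $K=a''/a$ and $p=f_0'$, they satisfy:
\begin{enumerate}
\item[(i)] $0<y<1$, $0<K<y^2$, $p>0$ and $0<p'<m$;
\item[(ii)] as $s\to-\infty$, the functions $e^{-s}a-1$, $f_0$ and all their derivatives are $O(e^s)$;
\item[(iii)] as $s\to+\infty$, $K^{(j)}=O(s^{-4-j})$ and $(a-s-s_0)^{(j)}=O(s^{-1-j})$ for some $s_0\in\R$ and all $j\geq0$.
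\end{enumerate}
\end{lma}

\begin{proof}
Since $K=y'+y^2$, the soliton equation is the planar system
\begin{equation}\label{eqn:ODE}
y'+my^2+py=m,\qquad p'=m(1-K).
\end{equation}
The eigenvalues of its linearization at the equilibrium $(y,p)=(1,0)$ solve $\mu^2+m\mu-2m=0$. One is negative. The other is $\mu\in(1,2)$, with eigenvector $(-1,\mu+2m)$. We take the branch of the unstable manifold which leaves in this direction.

The function $z=-y'=y^2-K$ and $K$ satisfy
\[
z'=-(my+p)z+my(1-y^2),\qquad K'=(m-1)yz-pK.
\]
Near $s=-\infty$, we have $0<y<1$ and $z,K,p>0$. As long as $z\geq 0$, the function $y$ stays below $1$. It also stays positive, since $y=0$ would give $z=-m$. Hence $z'>0$ at a first zero of $z$, so there is no such zero. The same then applies to $K$. It follows that $0<p'<m$, so the solution is global and (i) holds.

For $s\geq1$ we have $p\geq cs$, because $p'\geq m(1-y^2)$ and $y$ is decreasing. Also $py=m-K-(m-1)y^2<m$, so $y=O(s^{-1})$. We rewrite the equation for $K$ as
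\[
K'+bK=(m-1)y^3,\qquad b=p+(m-1)y\geq cs .
\]
By ODE comparison, $\xi'+b\xi=O(s^{-k})$ implies $\xi=O(s^{-k-1})$. Thus $K=O(s^{-4})$. Suppose $K^{(i)}=O(s^{-4-i})$ for $i<j$. Then $y'=K-y^2$ and \eqref{eqn:ODE} give $y^{(i)}=O(s^{-1-i})$ and $b^{(i)}=O(s^{1-i})$ for $i\leq j$. Differentiating $j$ times yields $(K^{(j)})'+bK^{(j)}=O(s^{-3-j})$, and so $K^{(j)}=O(s^{-4-j})$.

Let $a=\exp\int y$. It is increasing and convex, so $a\leq Csa'$ for $s\geq1$, and $(\log a')'=Ka/a'=O(s^{-3})$. We can therefore multiply $a$ by a constant so that $a'\to1$ as $s\to+\infty$. Integrating $a''=Ka$ twice gives (iii).

As $s\to-\infty$, the functions $y-1$, $p$ and their derivatives are $O(e^{\mu s})$. We obtain (ii) by translating $s$ so that $e^{-s}a\to1$, and setting $f_0=\int_{-\infty}^sp$.
\end{proof}

We write $\Lambda(g)$ for the pointwise largest eigenvalue of $v\mapsto\Rm(v)$ on symmetric $2$-tensors. The curvature tensor of the model is the sum of a tensor of constant curvature $-K$ on the whole tangent space and a tensor of constant curvature $-(y^2-K)$ on $\partial_s^\perp$. For constant curvature $-1$ we have $\langle\Rm(v),v\rangle=|v|^2-(\mathrm{tr}\,v)^2$. So (i) implies
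\begin{equation}\label{eqn:Lambda}
\Lambda\leq K+(y^2-K)=y^2\quad\text{on the model.}
\end{equation}

\subsection{The approximate solution}

From now on, $(M,g_+)$ and $h$ are as in Theorem~\ref{thm:main}, and $\lambda$ is large. Unless stated otherwise, constants are independent of $\lambda$.

By the regularity theorem of Chru\'sciel--Delay--Lee--Skinner \cite{CDLS}, in a suitable collar we have $g_+=x^{-2}(dx^2+h_x)$, where $h_x=h+O(x^2)$ is polyhomogeneous. Put $\rho=-\log x$. Multiplying $h$ by a constant only translates $\rho$ and rescales $\lambda$. We may thus assume that the collar contains $\{\rho\geq0\}=[0,\infty)\times\Sigma$, and that there
\begin{equation}\label{eqn:PE}
|\nabla^j(g_+-d\rho^2-e^{2\rho}h)|\leq C_je^{-2\rho}\quad\text{for all }j\geq0 .
\end{equation}
We extend $\rho$ smoothly to $M$, with values in $[-1,0)$ on the remaining part. Define
\[
A=\lambda\,a(\rho-\log\lambda)\quad\text{on }M,\qquad \hat g=d\rho^2+A^2h\quad\text{on }\{\rho\geq0\}.
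\]
The functions $y,K,p,f_0$ will always be evaluated at $\rho-\log\lambda$. Note that $A\geq1/4$, and $A\to e^\rho$ locally smoothly as $\lambda\to\infty$.

In an adapted orthonormal frame, the curvature of $\hat g$ differs from that of the model by $O(A^{-2})$. By the warped product formulas and \eqref{eqn:ODE},
\begin{equation}\label{eqn:hat}
\Ric(\hat g)+m\hat g-\hat\nabla^2f_0=\Ric(h),\qquad (\hat\Delta+p\,\partial_\rho)\log A=m,\qquad |\hat\nabla\log A|=y .
\end{equation}

Fix a cut-off function on $\R$ which equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$, and let $\chi$ be its value at $\rho-\frac14\log\lambda$. We set
\begin{gather*}
\bar g=\chi g_++(1-\chi)\hat g,\qquad \bar f=(1-\chi)f_0,\qquad X=\bn\bar f,\\
E=\Ric(\bar g)+m\bar g-\bn^2\bar f .
\end{gather*}
By \eqref{eqn:PE} and Lemma~\ref{lma:model}(ii), on $\{0\leq\rho\leq\frac14\log\lambda+1\}$ we have
\begin{equation}\label{eqn:overlap}
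|\nabla^j(g_+-\hat g)|\leq C_j(e^{-2\rho}+\lambda^{-3/4}),\qquad|\nabla^jf_0|\leq C_j\lambda^{-3/4}.
\end{equation}

By Lemma~\ref{lma:model}, the functions $y$, $K$, $p'$ and $py$ are bounded on $\R$ together with all their derivatives. Hence the injectivity radius of $\bar g$ is bounded below uniformly in $\lambda$, and for all $j\geq 0$,
\begin{equation}\label{eqn:bdd}
|\bn^j\Rm(\bar g)|+|\bn^{j+1}X|+|\bn^{j+1}\log A|+|X(\log A)|\leq C_j .
\end{equation}
The field $X$ itself grows linearly. For $\delta\geq0$ and a tensor $u$, we use the norms
\[
|u|_\delta=\sup_MA^\delta|u|_{\bar g},\qquad\|u\|_{k,\delta}=\sup_{x\in M}A(x)^\delta\,\|u\|_{C^{k,1/2}(B_{\bar g}(x,r_1))},
\]
where $r_1$ is a fixed small radius. The space of symmetric $2$-tensors with $\|u\|_{k,\delta}<\infty$ is denoted by $\mathcal C^k_\delta$.

\begin{lma}\label{lma:barrier}
There are $C,\rho_1>0$ such that for all large $\lambda$:
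\begin{enumerate}
\item[(a)] $\|E\|_{0,3/2}\leq C\lambda^{-1/8}$;
\item[(b)] for $\delta\in\{\frac54,\frac32\}$, we have $\left(\bar\Delta+X+2\Lambda(\bar g)\right)A^{-\delta}\leq-\frac1{16}A^{-\delta}$ on $\{\rho\geq\rho_1\}$.
\end{enumerate}
\end{lma}

\begin{proof}
The tensor $E$ vanishes for $\rho\leq\frac14\log\lambda$. In the cut-off region, $A$ is comparable to $\lambda^{1/4}$, while $E$ and its derivatives are $O(\lambda^{-1/2})$ by \eqref{eqn:overlap}. Beyond this region, $A\geq c\lambda^{1/4}$ and $E=\Ric(h)$, so $|\bn^jE|\leq C_jA^{-2}$. This proves (a).

By \eqref{eqn:hat}, $(\hat\Delta+p\,\partial_\rho)A^{-\delta}=(\delta^2y^2-m\delta)A^{-\delta}$. Together with \eqref{eqn:Lambda} and \eqref{eqn:overlap}, this gives
\[
A^{\delta}\left(\bar\Delta+X+2\Lambda(\bar g)\right)A^{-\delta}\leq(\delta^2+2)y^2-m\delta+C(e^{-2\rho}+A^{-2}+\lambda^{-3/4})
\]
on $\{\rho\geq0\}$. Since $y<1$ and $m\geq3$, we have $(\delta^2+2)y^2-m\delta\leq\delta^2-3\delta+2\leq-\frac3{16}$ for both values of $\delta$. The last term is less than $\frac18$ on $\{\rho\geq\rho_1\}$ if $\rho_1$ and $\lambda$ are large.
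\end{proof}

\subsection{Linear estimates}

We consider operators on tensors of the form
\[
P=b^{ij}\bn_i\bn_j+\bn_X+B,
\]
where $\frac12\bar g^{-1}\leq b\leq2\bar g^{-1}$ and $B$ is a bundle endomorphism. Given a function $\beta$ with $\langle Bv,v\rangle\leq\beta|v|^2$, let $P_0=b^{ij}\bn_i\bn_j+X+\beta$, acting on functions. The next lemma holds on any Riemannian manifold, with any vector field $X$.

\begin{lma}\label{lma:comparison}
Let $\Omega$ be a closed domain, and let $\phi,\psi>0$ satisfy $P_0\phi\leq-c\phi$ and $P_0\psi\leq0$ on $\Omega$, for some $c>0$. If $u$ is a $C^2$ tensor with $|u|=o(\psi)$ at infinity in $\Omega$, then
\[
\sup_\Omega\frac{|u|}\phi\leq\sup_{\partial\Omega}\frac{|u|}\phi+c^{-1}\sup_\Omega\frac{|Pu|}\phi .
\]
\end{lma}

\begin{proof}
Let $N$ be larger than the right hand side and let $\e>0$. If $\theta=\sup_\Omega|u|/(N\phi+\e\psi)>1$, then the supremum is attained at an interior point. At that point, Kato's inequality gives
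\[
-cN\phi\leq-|Pu|\leq P_0|u|\leq\theta P_0(N\phi+\e\psi)\leq-\theta cN\phi,
\]
which is impossible. The result follows by letting $\e\to0$.
\end{proof}

Schauder estimates in the presence of an unbounded drift go back to Lunardi \cite{Lun}, and were adapted to expanders in \cite{Der,BC}. We need them with constants independent of $\lambda$.

\begin{lma}\label{lma:schauder}
Suppose $\|b\|_{0,0}+\|B\|_{0,0}\leq N$. There is $C$, depending on $N$, $\delta$ and the rank of $u$ but not on $\lambda$, such that every tensor $u\in C^{2,1/2}_{loc}$ satisfies
\[
\|u\|_{2,\delta}\leq C\left(\|Pu\|_{0,\delta}+|u|_\delta\right).
\]
\end{lma}

\begin{proof}
Let $\varphi_t$ be the flow of $-X$. For $t\in[-1,0]$, set $U(t)=\varphi_t^*u$, $\bar g_t=\varphi_t^*\bar g$ and $b_t=\varphi_t^*b$. Since $\L_Xu=\bn_Xu+\bn X*u$, we have
\[
\partial_tU-b_t^{ij}\nabla^{\bar g_t}_i\nabla^{\bar g_t}_jU=\varphi_t^*\left(Bu+\bn X*u-Pu\right).
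\]
By \eqref{eqn:bdd}, the metrics $\bar g_t$ are uniformly equivalent to $\bar g$, with $\bn$-derivatives of every order uniformly bounded. Also $A\circ\varphi_t$ is uniformly comparable to $A$.

In normal coordinates on $B_{\bar g}(x,2r_1)$, this is therefore a uniformly parabolic system with scalar principal part. Its coefficients are continuous in time and uniformly bounded in $C^{1/2}$ in space. The interior Schauder estimate holds under H\"older continuity in space alone \cite{Bra}, and the lower order coupling is absorbed by interpolation. Evaluating this estimate at $t=0$ proves the lemma.
\end{proof}

We can now invert the operator $Lu=\bar\Delta u+\bn_Xu+2\Rm_{\bar g}(u)$ uniformly in $\lambda$.

\begin{prop}\label{prop:inverse}
There is $C>0$ such that for all large $\lambda$ and every $v\in\mathcal C^0_{3/2}$, there is a unique $u\in\mathcal C^2_{3/2}$ with $Lu=v$. Moreover, $\|u\|_{2,3/2}\leq C\|v\|_{0,3/2}$.
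\end{prop}

\begin{proof}
We start with the a-priori estimate. By Lemma~\ref{lma:schauder}, it suffices to bound $|u|_{3/2}$. If this fails, there are $\lambda_i\to\infty$ and $u_i\in\mathcal C^2_{3/2}$ with $|u_i|_{3/2}=1$ and $\|Lu_i\|_{0,3/2}\to0$. We apply Lemma~\ref{lma:comparison} on $\{\rho\geq\rho_1\}$ with $\phi=A^{-3/2}$ and $\psi=A^{-5/4}$. By Lemma~\ref{lma:barrier}(b), this gives
\[
\sup_{\{\rho\leq\rho_1\}}A^{3/2}|u_i|\to1 .
\]
On any compact set, $\bar g=g_+$ and $X=0$ for large $i$. So a subsequence converges in $C^2_{loc}$ to a tensor $u\neq0$ with
\[
L_+u:=\Delta_{g_+}u+2\Rm_{g_+}(u)=0,\qquad|u|\leq e^{-3\rho/2}.
\]

By \eqref{eqn:PE}, for every fixed $\delta$,
\[
\left(\Delta_{g_+}+2\Lambda(g_+)\right)e^{-\delta\rho}=\left(\delta^2-m\delta+2+O(e^{-2\rho})\right)e^{-\delta\rho}.
\]
The number $\delta^2-m\delta+2$ is negative for $\delta=\frac54$ and for $\delta=\delta_0:=\frac m2+\frac14$. We use Lemma~\ref{lma:comparison} for $g_+$ near infinity, with $\phi=e^{-\delta_0\rho}$ and $\psi=e^{-5\rho/4}$, to obtain $|u|\leq Ce^{-\delta_0\rho}$. The volume form of $g_+$ grows like $e^{m\rho}$, so $u\in L^2$. This contradicts the non-degeneracy of $g_+$, and proves the estimate and the uniqueness.

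For the existence, take a compactly supported function $\zeta\geq0$ which is so large on $\{\rho\leq\rho_1\}$ that the inequalities in Lemma~\ref{lma:barrier}(b) hold on all of $M$ after replacing $2\Lambda(\bar g)$ by $2\Lambda(\bar g)-\zeta$. By Lemma~\ref{lma:comparison} and the Fredholm alternative, the Dirichlet problem for $(L-\zeta)u=v$ on $\{\rho\leq j\}$ is uniquely solvable, and $A^{3/2}|u|\leq16|v|_{3/2}$.

Letting $j\to\infty$ and using Lemma~\ref{lma:schauder}, we obtain a bounded right inverse $G:\mathcal C^0_{3/2}\to\mathcal C^2_{3/2}$ of $L-\zeta$. The operator $\zeta G$ is compact on $\mathcal C^0_{3/2}$. The operator $LG=I+\zeta G$ is injective by the first part, and hence it is surjective.
\end{proof}

\section{Existence of expanding gradient solitons}\label{sec:exist}

We now perturb $(\bar g,\bar f)$ to an exact solution.

\begin{thm}\label{thm:exist}
For all large $\lambda$, there is an expander $(M,g,f)$ asymptotic to $C(\Sigma,\lambda^2h)$ such that
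\[
\|g-\bar g\|_{2,3/2}\leq C\lambda^{-1/8},\qquad\nabla^gf=X+W,
\]
where $W^k=g^{ij}\big(\Gamma^k_{ij}(g)-\Gamma^k_{ij}(\bar g)\big)$.
\end{thm}

\begin{proof}
Write $g=\bar g+u$ and $V=X+W$. We first solve the soliton equation with vector field $V$.

\begin{claim}\label{claim:solve}
For all large $\lambda$, there is a smooth $u$ with $\|u\|_{2,3/2}\leq C\lambda^{-1/8}$ such that
\begin{equation}\label{eqn:V}
\L_Vg=2\Ric(g)+2mg .
\end{equation}
\end{claim}

\begin{proof}[Proof of Claim]
By \cite[Lemma 2.1]{Shi},
\[
-2\Ric(g)+\L_Wg=-2\Ric(\bar g)+\bar\Delta u+2\Rm_{\bar g}(u)-\Ric(\bar g)\circ u-u\circ\Ric(\bar g)+Q(u),
\]
where
\[
Q(u)=(g^{ij}-\bar g^{ij})\bn_i\bn_ju+g^{-1}*g^{-1}*\bn u*\bn u+g^{-1}*\Rm(\bar g)*u*u .
\]
The unbounded field $X$ enters only linearly, through
\[
\L_Xg=2\bn^2\bar f+\bn_Xu+\bn^2\bar f\circ u+u\circ\bn^2\bar f .
\]
Adding the two identities shows that \eqref{eqn:V} is equivalent to
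\begin{equation}\label{eqn:fixed}
Lu=2E+E\circ u+u\circ E-Q(u).
\end{equation}

Since $A\geq1/4$, on a small ball of $\mathcal C^2_{3/2}$ whose radius is independent of $\lambda$ we have
\[
\|Q(u)-Q(u')\|_{0,3/2}\leq C\left(\|u\|_{2,3/2}+\|u'\|_{2,3/2}\right)\|u-u'\|_{2,3/2}.
\]
By Lemma~\ref{lma:barrier}(a) and Proposition~\ref{prop:inverse}, the map
\[
u\mapsto L^{-1}\left(2E+E\circ u+u\circ E-Q(u)\right)
\]
is thus a contraction of the ball of radius $C'\lambda^{-1/8}$, for a suitable $C'$ and all large $\lambda$. Its fixed point is smooth by elliptic regularity.
\end{proof}

The metric $g$ is complete, being uniformly equivalent to $\bar g$. For the rest of this proof, $\lambda$ is fixed and constants may depend on it. In particular, $A$, $|X|$ and $\rho$ are mutually comparable near infinity. By the definition of $W$, every function $\xi$ satisfies
\begin{equation}\label{eqn:drift}
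(\Delta_g+V)\xi=g^{ij}\bn_i\bn_j\xi+X\xi .
\end{equation}

\begin{claim}\label{claim:gradient}
There is a smooth function $f$ with $V=\nabla^gf$.
\end{claim}

\begin{proof}[Proof of Claim]
We first look for a solution of $(\Delta_g+V-2m)f=0$ close to $\bar f$. By \eqref{eqn:drift},
\[
\sigma:=(\Delta_g+V-2m)\bar f=g^{ij}\bn_i\bn_j\bar f+|X|^2_{\bar g}-2m\bar f .
\]
Near infinity, $|X|_{\bar g}^2-2m\bar f=p^2-2mf_0$, whose derivative is $-2mpK=O(\rho^{-3})$. Hence $\|\sigma\|_{0,0}<\infty$.

Solving Dirichlet problems on an exhaustion gives a smooth function $\xi$ with $(\Delta_g+V-2m)\xi=-\sigma$ and $|\xi|\leq\sup|\sigma|/2m$. By \eqref{eqn:drift} and Lemma~\ref{lma:schauder}, $|d\xi|$ is bounded. We take $f=\bar f+\xi$. The $1$-form
\[
\eta=g(V,\cdot)-df=u(X,\cdot)+g(W,\cdot)-d\xi
\]
is then bounded, and we show that it vanishes.

The following computations are with respect to $g$. Consider the operator $\mathcal D=-(dd^*+d^*d)+\L_V-2m$ on differential forms. It commutes with $d$ and $\mathcal Df=0$, so $\mathcal D(df)=0$. The contracted Bianchi identity applied to \eqref{eqn:V} gives $\Delta V+\Ric(V)=0$. By the Bochner formula and \eqref{eqn:V}, the form $V^\flat=g(V,\cdot)$ satisfies
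\[
\mathcal DV^\flat=\Delta V^\flat-\Ric(V,\cdot)+(\L_Vg)(V,\cdot)-2mV^\flat=\Delta V^\flat+\Ric(V,\cdot)=0 .
\]
Therefore $\mathcal D\eta=0$.

Using \eqref{eqn:V} once more, $\langle\L_V\eta,\eta\rangle=\frac12V|\eta|^2+\Ric(\eta,\eta)+m|\eta|^2$. So the Ricci terms in $\langle\mathcal D\eta,\eta\rangle$ cancel, and
\[
(\Delta+V)|\eta|^2=2|\nabla\eta|^2+2m|\eta|^2 .
\]
By \eqref{eqn:bdd} and \eqref{eqn:drift}, $(\Delta+V)\log A\leq C$. For $\e>0$, the function $|\eta|^2-\e\log A$ attains its maximum, since $\eta$ is bounded and $A\to\infty$ at infinity. At the maximum point, $2m|\eta|^2\leq C\e$. It follows that $|\eta|^2\leq\e(C+\log A)$ on $M$, and letting $\e\to0$ gives $\eta=0$.
\end{proof}

Thus $(g,f)$ solves \eqref{eqn:soliton}. It remains to improve the decay of $u$.

\begin{claim}\label{claim:decay}
For every $k\geq0$, we have $\|\bn^ku\|_{2,k+2}<\infty$.
\end{claim}

\begin{proof}[Proof of Claim]
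Near infinity, $\bar g=\hat g$ and $\bn X-m\,\mathrm{Id}=\Ric(\bar g)-E$. By Lemma~\ref{lma:model}(iii), if $T$ is any of $\Rm(\bar g)$, $E$ and $\bn X-m\,\mathrm{Id}$, then
\[
|\bn^iT|=O(A^{-2-i}),\qquad|\bn^i(\Rm(\bar g)*X)|=O(A^{-1-i})\quad\text{for all } i\geq0.
\]
Suppose the claim holds for all orders less than $k$, and put $u_k=\bn^ku$. Then $\|u_k\|_{1,k+1}<\infty$. When $k=0$, this follows instead from Claim~\ref{claim:solve}. In particular,
\begin{equation}\label{eqn:induct}
\|\bn^ju\|_{0,j+2}<\infty\ \text{ for }j<k,\qquad\|\bn^ju\|_{0,j}<\infty\ \text{ for }j\leq k+1 .
\end{equation}

We apply $\bn^k$ to \eqref{eqn:fixed} and commute derivatives. Each commutation with $\bn_X$ contributes one copy of $m\,u_k$. The result expresses
\[
P_ku_k:=g^{ij}\bn_i\bn_ju_k+\bn_Xu_k+km\,u_k
\]
as a sum of terms of the following types, with coefficients depending smoothly on $u$:
\begin{itemize}
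\item $\bn^iT$ times derivatives of $u$ of total order $k-i$;
\item products of derivatives of $u$, each of order at most $k+1$, of total order $k+2$;
\item $\bn^i(\Rm(\bar g)*X)*\bn^{k-1-i}u$.
\end{itemize}
By \eqref{eqn:induct}, $\|P_ku_k\|_{0,k+2}<\infty$.

At infinity we have $X(\log A)=py\to m$ and $|\bn^2A^{-\delta}|=o(A^{-\delta})$. Hence
\[
\left(g^{ij}\bn_i\bn_j+X+km\right)A^{-\delta}=\left(m(k-\delta)+o(1)\right)A^{-\delta}.
\]
Since $|u_k|=O(A^{-k-1})$, Lemma~\ref{lma:comparison} applies near infinity with $\phi=A^{-k-2}$ and $\psi=A^{-k-1/2}$. It gives $|u_k|_{k+2}<\infty$, and Lemma~\ref{lma:schauder} completes the induction.
\end{proof}

Finally, let $r=\rho-\log\lambda+s_0$. By Lemma~\ref{lma:model}(iii), $\hat g$ satisfies \eqref{eqn:AC} with $\gamma=\lambda^2h$. By Claim~\ref{claim:decay}, so does $g$.
\end{proof}

\section{Stability and non-uniqueness of expanders}\label{sec:index}

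The barrier also prevents low energy tensors from escaping along the neck. We use this to compare the two quadratic forms.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $(g_\lambda,f_\lambda)$ be given by Theorem~\ref{thm:exist}, normalized so that $f_\lambda$ vanishes at a fixed point. Then (1) holds. On any compact set, $\bar g=g_+$ and $X=E=0$ for large $\lambda$. So (2) follows from the bound on $g_\lambda-\bar g$ and elliptic estimates for \eqref{eqn:fixed}. In particular, $f_\lambda\to0$ locally smoothly.

We turn to (3). Let $q_\lambda$ and $q_+$ be the quadratic forms of $g_\lambda$ and $g_+$, and let $w=A^{-3/2}$. For compactly supported $v$, integration by parts gives
\begin{equation}\label{eqn:ground}
q_\lambda(v)=\int_M\left(w^2|\nabla(v/w)|^2+\langle H_\lambda v,v\rangle\right)e^{f_\lambda}d\mu_{g_\lambda},
\end{equation}
where
\[
H_\lambda=-w^{-1}(\Delta_{g_\lambda}+\nabla f_\lambda)w-2\Rm_{g_\lambda}.
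\]
By \eqref{eqn:drift}, \eqref{eqn:bdd} and Theorem~\ref{thm:exist}, $H_\lambda$ differs by $O(\lambda^{-1/8})$ from the corresponding expression for $(\bar g,\bar f)$. Lemma~\ref{lma:barrier}(b) then shows that for large $\lambda$,
\begin{equation}\label{eqn:H}
H_\lambda\geq\tfrac1{32}\ \text{ on }\{\rho\geq\rho_1\},\qquad|H_\lambda|\leq C\ \text{ on }M .
\end{equation}

Letting $\lambda\to\infty$, we see that \eqref{eqn:ground} and \eqref{eqn:H} also hold for $q_+$, with $w_+=e^{-3\rho/2}$. By density, the identity for $q_+$ holds on $H^1(M,g_+)$. In particular, the spectrum of $-L_+$ below $\frac1{32}$ is discrete. The index $\iota$ of $g_+$ is thus finite, and by non-degeneracy $q_+$ is coercive on the orthogonal complement of the negative eigentensors.

We approximate these eigentensors in $H^1$ by smooth compactly supported tensors $v_1,\dots,v_\iota$. If the approximation is close enough, $q_+$ is negative definite on their span, and positive definite on their $L^2(g_+)$-orthogonal complement in $H^1$. By (2), $q_\lambda$ is negative definite on the same span for large $\lambda$.

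It remains to find $c>0$ such that for all large $\lambda$,
\begin{equation}\label{eqn:coercive}
q_\lambda(v)\geq c\int_M|v|^2e^{f_\lambda}d\mu_{g_\lambda}
\end{equation}
whenever $v$ is compactly supported and $L^2(g_+)$-orthogonal to $v_1,\dots,v_\iota$. Indeed, the min-max principle then shows that $-L_{f_\lambda}$ has exactly $\iota$ negative eigenvalues and that the rest of its spectrum lies in $[c,\infty)$.

Suppose \eqref{eqn:coercive} fails. Then there are $\lambda_i\to\infty$ and such tensors $v^i$, of unit weighted $L^2$ norm, with $\limsup q_{\lambda_i}(v^i)\leq0$. By \eqref{eqn:ground} and \eqref{eqn:H}, the $v^i$ are bounded in $H^1_{loc}$, and their $L^2$ norms on $\{\rho\leq\rho_1\}$ are bounded away from zero. A subsequence converges weakly in $H^1_{loc}$ and strongly in $L^2_{loc}$ to some $v\neq0$. The limit lies in $L^2(g_+)$ and is orthogonal to each $v_j$.

The integrand in \eqref{eqn:ground} is non-negative outside $\{\rho\leq\rho_1\}$. By lower semi-continuity, the right hand side of \eqref{eqn:ground} for $g_+$ and $v$ is therefore non-positive. Since $|\nabla\log w_+|$ is bounded, $v\in H^1$ and $q_+(v)\leq0$. This contradicts the choice of the $v_j$.
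\end{proof}

For the corollaries, we recall that a Poincar\'e--Einstein metric with non-positive sectional curvature is strictly stable. Non-degeneracy is part of \cite[Theorem A]{Lee}. That the index is zero follows from Koiso's inequality \cite{Koi},
\[
\int_M|\nabla v|^2\geq\int_M m|v|^2+\langle\Rm(v),v\rangle .
\]
Indeed, in an eigenframe of $v$ with sectional curvatures $K_{ij}\leq0$, we have
\[
\langle\Rm(v),v\rangle=\sum_{i\neq j}K_{ij}v_{ii}v_{jj}\leq\sum_{i\neq j}|K_{ij}|v_{ii}^2=m|v|^2,
\]
and hence $q_+\geq0$.

\begin{proof}[Proof of Corollary~\ref{cor:hyp}]
By \cite[Theorem A]{Lee}, every conformal class sufficiently close to $[h_0]$ is the conformal infinity of a Poincar\'e--Einstein metric on $M$. For $M=\mathbb H^n$, see also \cite{GL}. These metrics are constructed by the inverse function theorem and are uniformly $C^2$ close to the hyperbolic metric. They have negative sectional curvature if $\mathcal U$ is small, so they are strictly stable and Theorem~\ref{thm:main} applies.
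\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:many}]
Let $h_0$ be a flat metric conformal to $h$, and write $(T^3,h_0)=\R^3/\Gamma$. On $\R^2\times\R^2$, consider the toral black hole
\[
U^{-1}dr^2+U\,d\theta^2+r^2(dx_1^2+dx_2^2),\qquad U=r^2-r^{-1},\quad r\geq1,\quad\theta\in\R/\tfrac{4\pi}3\mathbb Z .
\]
This metric is smooth and has $\Ric=-3g$. Its curvature operator is diagonal, with sectional curvatures $-1+r^{-3}$ and $-1-\frac12r^{-3}$ on the coordinate planes. So it is non-positively curved, and the norm of its Weyl tensor is a positive multiple of $r^{-3}$.

Let $\tau\in\Gamma$ be a primitive vector of length $\ell$. We rescale and rotate $\Gamma$ so that $\tau=(\frac{4\pi}3,0,0)$ in the coordinates $(\theta,x_1,x_2)$. As in \cite{And}, the quotient by $\Gamma/\mathbb Z\tau$ is a Poincar\'e--Einstein metric $g_+^\tau$ on $\R^2\times T^2$ with conformal infinity $[h]$. It is strictly stable. Its Weyl tensor is largest exactly on the torus $\{r=1\}$, which has area $(\frac{4\pi}3)^2\ell^{-3}\,\mathrm{Vol}(h_0)$. Hence $N$ primitive vectors of distinct lengths give $N$ pairwise non-isometric Einstein metrics. Theorem~\ref{thm:main} turns each of them into strictly stable expanders $g^\tau_\lambda$ asymptotic to $C(T^3,\lambda^2h)$.

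Suppose that for two of these vectors $\tau\neq\tau'$, there are isometries $\Phi_i$ from $g^\tau_{\lambda_i}$ to $g^{\tau'}_{\lambda_i}$ with $\lambda_i\to\infty$. The model soliton is locally conformally flat. By \eqref{eqn:overlap} and Theorem~\ref{thm:exist}, the Weyl tensor of $g_\lambda^{\tau'}$ is thus $O(e^{-2\rho}+A^{-2}+\lambda^{-1/8})$. It follows that the images under $\Phi_i$ of a given point of $\{r=1\}$ stay in a fixed compact set. By Theorem~\ref{thm:main}(2), a subsequence of $\Phi_i$ converges to an isometry from $g_+^\tau$ to $g_+^{\tau'}$, which is a contradiction.
\end{proof}

\end{document}
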